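# The exponent 3/7 in Linnik's problem on two squares and a small square

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove unconditionally that every sufficiently large integer $n\not\equiv0,4,7\pmod 8$ can be written as $x^2+y^2+z^2$ with $0<z\le n^{3/7+\varepsilon}$. More generally, the lattice points on the sphere of radius $\sqrt n$ are equidistributed in every slab of width $n^{3/7+\varepsilon}$. The best previous exponent was $4/9$, obtained by Humphries and Radziwiłł for squarefree $n\equiv 3\pmod 8$ from Weyl-strength bounds for twisted $L$-functions. Our main input is a bound for Fourier coefficients of half-integral weight forms that goes beyond the Weyl bound on average over the weight.

## 1. Introduction

Call $n$ *admissible* if $n\not\equiv 0,4,7\pmod 8$, and put $E(n)=\{\mathbf x\in\mathbb Z^3:|\mathbf x|^2=n\}$. Linnik [Li] conjectured that every large odd squarefree admissible $n$ has a representation $n=x^2+y^2+z^2$ with $|z|\le n^\varepsilon$.

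Wooley [Wo] proved this for almost all admissible $n$. Sun and Zhao [SZ] recently found the optimal scale $\sqrt{\log n}$ for almost all $n$. For individual $n$ the known results are much weaker.

- The equidistribution theorem of Duke [Du], Duke and Schulze-Pillot [DS], and Golubeva and Fomenko [GF1] gives $|z|=o(\sqrt n)$.
- Golubeva and Fomenko [GF2] obtained $|z|\le n^{1/2-7/705+\varepsilon}$.
- Humphries and Radziwiłł [HR] obtained $|z|\le n^{4/9+\varepsilon}$ for squarefree $n\equiv3\pmod 8$.
- Under the generalised Lindelöf hypothesis the exponent is $1/3$ [HR, BG].

Linnik's conjecture remains open. We prove the following.

**Theorem 1.** *Let $\varepsilon>0$, let $n$ be admissible, let $\mathbf w\in\mathbb R^3$ be a unit vector, and let $I\subset[-\sqrt n,\sqrt n]$ be an interval of length $|I|\ge n^{3/7+\varepsilon}$. Then*
$$\#\{\mathbf x\in E(n):\mathbf x\cdot\mathbf w\in I\}=\frac{|I|}{2\sqrt n}\,|E(n)|\,\bigl(1+O_\varepsilon(n^{-\varepsilon/9})\bigr).$$
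*The same holds with $E(n)$ replaced by its subset of primitive vectors. In particular, every sufficiently large admissible $n$ has a primitive representation*
$$n=x^2+y^2+z^2,\qquad 0<z\le n^{3/7+\varepsilon}.$$

The constants are ineffective because we use Siegel's theorem.

### The main estimate

Let $G=\Gamma_0(4)$ and $\theta(z)=\sum_{m\in\mathbb Z}e(m^2z)$. For an integer $\ell\ge1$ we always write $k=\ell+\frac32$. For $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in G$ put
$$j_\ell(\gamma,z)=\Bigl(\frac{\theta(\gamma z)}{\theta(z)}\Bigr)^3(cz+d)^\ell=\epsilon_d\Bigl(\frac cd\Bigr)(cz+d)^{k},$$
with the conventions of [Sh]. Here $\epsilon_d=1$ or $i$ according as $d\equiv1$ or $3\pmod 4$.

For even $\ell$, let $\mathcal S_\ell$ be the space of cusp forms $g=\sum a_g(m)e(mz)$ on $G$ with this automorphy factor. Its norm is given by $\|g\|^2=\int_{G\backslash\mathbb H}|g|^2y^{k-2}dx\,dy$. Define
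$$\Delta_\ell(n)=\frac{\Gamma(k-1)}{(4\pi n)^{k-1}}\sup_{\|g\|\le1}|a_g(n)|^2,\qquad \mathcal M(K;n)=\sum_{\substack{2\le \ell\le K\\ \ell\text{ even}}}\ell\,\Delta_\ell(n).$$
The supremum equals the sum of $|a_g(n)|^2$ over any orthonormal basis.

**Theorem 2.** *If $4\nmid n$ and $K\ge1$, then*
$$\mathcal M(K;n)\ll_\varepsilon n^\varepsilon\bigl(n^{3/7}+(nK)^{2/5}+K^2\bigr).$$

Iwaniec [Iw1] proved the bound $n^{3/7+\varepsilon}$ for one fixed weight. Theorem 2 gives the same bound for the sum over all of the $\asymp n^{1/7}$ basis forms of weight up to $n^{1/14}$.

To compare with $L$-functions, let $n\equiv 3\pmod 4$ be squarefree. By the Kohnen–Zagier formula [KZ], each level one eigenform $f$ of weight $2\ell+2$ contributes $\asymp L(\frac12,f\otimes\chi_{-n})/L(1,\mathrm{sym}^2f)$ to $\mathcal M(K;n)$. For the sum of these contributions, the cubic moment [CI, Y1] gives $n^{1/3}K^2$. A trivial treatment of the Petersson formula gives $n^{1/2}+K^2$. (Both bounds hold up to factors $(nK)^\varepsilon$.) Theorem 2 improves on both when $n^{1/21+\varepsilon}\le K\le n^{1/4-\varepsilon}$. At $K=n^{1/14}$ it shows that the average central value is $O(n^{2/7+\varepsilon})$, below the Weyl exponent $1/3$.

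### Method

Following Iwaniec [Iw1], we raise the level by an auxiliary integer $N$ and average over $N$. His argument leads to Kloosterman fractions $e(4n\bar a/v)$ with $N\mid av$.

We instead embed $\mathcal S_\ell$ in a space of vector-valued forms for a Weil representation modulo $N$, of the kind attached to Jacobi forms in [GKZ]. We then sum over $\ell$ of *both* parities. This preserves positivity and leaves only the terms with $N\mid a$.

In the critical range $a\asymp v\asymp n^{3/7}$ we must save $v^{1/6}$. The known bounds for general bilinear forms with Kloosterman fractions [DFI, BC, Pa] save at most $v^{1/12}$, so we exploit the factorisation of $a$.

- For $v\le a$ we use a fourth moment, in the spirit of Karatsuba [Ka], and bound it by Young's large sieve for rationals [Y2].
- For $v\ge a$ we combine the $q$-van der Corput method [HB] with a switch to the complementary divisor, as in [DFI].

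### Notation and quoted results

We write $A\preccurlyeq B$ if $A\ll_\varepsilon n^\varepsilon B$ for every $\varepsilon>0$. The divisor function is $\tau$. A star restricts a sum to reduced residues or to primitive characters.

Besides the classical large sieve and Weil's bound for Kloosterman sums [IK], we use the following three results.

**Young** [Y2, Theorem 1.2, summed over dyadic ranges]. For $Q,H\ge1$ and complex numbers $c_{a,b}$ supported on coprime positive integers with $ab\le H$,
$$\sum_{v\le Q}\ \sideset{}{^*}\sum_{x\bmod v}\Bigl|\sum_{(ab,v)=1}c_{a,b}\,e\Bigl(\frac{xa\bar b}{v}\Bigr)\Bigr|^2\ll_\varepsilon (Q^2+H)^{1+\varepsilon}\sum|c_{a,b}|^2.\tag{1.1}$$

**Burgess** [Bu]. For a nonprincipal character $\chi$ to any modulus $r$,
$$\sum_{u\le U}\chi(u)\ll_\varepsilon U^{1/2}r^{3/16+\varepsilon}.\tag{1.2}$$

**Gallagher** [Ga]. For $T\ge 1$ and finitely supported $(x_v)$,
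$$\int_{-T}^T\Bigl|\sum_v x_vv^{it}\Bigr|^2dt\ll T^2\int_0^\infty\Bigl|\sum_{y<v\le ye^{1/T}}x_v\Bigr|^2\frac{dy}y.\tag{1.3}$$

## 2. A positivity inequality

In Sections 2 and 3, $N$ is a product of two distinct primes, both congruent to $1$ modulo $4$ and coprime to $n$.

### 2.1. Vector-valued forms

For $p\mid N$ let $\psi_p(x)=e(n\overline{(N/p)}\,x/p)$, so that $\prod_p\psi_p(x)=e(nx/N)$. The Weil representation $\rho_p$ of $SL_2(\mathbb F_p)$ (see [Ge]) is the unitary representation on $\mathbb C^{\mathbb F_p}$ with matrix entries
$$\rho_p(\gamma)_{x,y}=\begin{cases}\Bigl(\sum_{t\bmod p}\psi_p(\bar ct^2)\Bigr)^{-1}\psi_p\bigl(\bar c(ax^2-2xy+dy^2)\bigr),&p\nmid c,\\[2mm] \bigl(\frac ap\bigr)\psi_p(abx^2)\,1_{y=ax},&p\mid c.\end{cases}$$
The Gauss sum here is real because $p\equiv1\pmod4$.

Let $\rho=\bigotimes_{p\mid N}\rho_p$. It acts on $\mathbb C^{\mathbb Z/N}$, with standard basis $(\mathbf e_x)$. Put $\mathbf 1=\sum_x\mathbf e_x$ and $\mathsf T=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. The formula above gives the following properties.

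- **(R1)** $\rho(\mathsf T)\mathbf e_x=e(nx^2/N)\mathbf e_x$ and $\rho(-\mathrm{Id})\mathbf e_x=\mathbf e_{-x}$.
- **(R2)** If $N\mid b$, then $\rho(\gamma)\mathbf 1=(\frac dN)\mathbf 1$.
- **(R3)** If $\gamma^*=\left(\begin{smallmatrix}-a&b\\c&-d\end{smallmatrix}\right)$, then $\rho(\gamma^*)_{1,-1}=\overline{\rho(\gamma)_{1,1}}$.
- **(R4)** If $N_0=(c,N)$, then $|\rho(\gamma)_{1,1}|=(N_0/N)^{1/2}1_{d\equiv1\,(N_0)}$. If $N_0=1$, then
$$\rho(\gamma)_{1,1}=\Bigl(\frac{nc}N\Bigr)N^{-1/2}\,e\Bigl(\frac{n\bar c(a+d-2)}N\Bigr).$$

For $F:\mathbb H\to\mathbb C^{\mathbb Z/N}$ put $(F|\gamma)(z)=j_\ell(\gamma,z)^{-1}\rho(\gamma)^{-1}F(\gamma z)$. For each $\ell\ge1$, even or odd, let $\mathcal S_\ell(\rho)$ be the space of holomorphic $F$ such that $F|\gamma=F$ for all $\gamma\in G$ and $y^{k/2}|F|$ is bounded. We give it the Petersson norm as before.

By (R1), the component $F_1$ has a Fourier expansion with frequencies in $n/N+\mathbb Z$. Let $A(F)$ be the coefficient of $e(nz/N)$, and put
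$$\Delta_\ell(n;N)=\frac{\Gamma(k-1)}{(4\pi n/N)^{k-1}}\sup_{\|F\|\le1}|A(F)|^2\ \ge0 .$$

**Lemma 2.1.** *For even $\ell\geq 2$ we have $\Delta_\ell(n)\le 18N\,\Delta_\ell(n;N)$.*

*Proof.* Let $g\in\mathcal S_\ell$ and $G'=\{\gamma\in G:N\mid b\}$. For $\gamma\in G'$ we have
$$g(\gamma z/N)=\Bigl(\frac Nd\Bigr)j_\ell(\gamma,z)\,g(z/N),$$
and $(\frac Nd)=(\frac dN)$. By (R2), $g(z/N)\mathbf 1$ is invariant under $G'$. Hence
$$F(z)=\sum_{\gamma\in G'\backslash G}j_\ell(\gamma,z)^{-1}g(\gamma z/N)\,\rho(\gamma)^{-1}\mathbf 1$$
lies in $\mathcal S_\ell(\rho)$.

The cosets correspond to top rows $(a:b)\in\prod_{p\mid N}\mathbb P^1(\mathbb F_p)$, so there are at most $2N$ of them. Up to sign, the local vector $\rho_p(\gamma)^{-1}\mathbf 1$ is $(\psi_p(-jx^2))_x$ if $(a:b)=(1:j)$. It is $\sqrt p\,\mathbf e_0$ if $(a:b)=(0:1)$. Therefore only the cosets of $\mathsf T^j$ with $0\le j<N$ contribute to $F_1$, and
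$$F_1(z)=\sum_{j=0}^{N-1}e(-nj/N)\,g\Bigl(\frac{z+j}N\Bigr),\qquad A(F)=Na_g(n).$$

The matrix whose columns are the $p+1$ local vectors has squared operator norm at most $2p+p$. This follows from Parseval, since $x\mapsto x^2$ is at most two-to-one. Taking the tensor product over the two primes and unfolding,
$$\|F\|^2\le 9N\int_{G'\backslash\mathbb H}|g(z/N)|^2y^{k-2}dx\,dy\le 18N^{k+2}\|g\|^2 .$$
The lemma follows. ∎

### 2.2. The Petersson formula

Since $k>2$, the Poincaré series
$$\mathcal P=\frac12\sum_{\gamma\in\langle\mathsf T\rangle\backslash G}\bigl(e(nz/N)\mathbf e_1\bigr)\big|\gamma$$
converges absolutely and lies in $\mathcal S_\ell(\rho)$. Unfolding gives $\langle F,\mathcal P\rangle=\Gamma(k-1)(4\pi n/N)^{1-k}A(F)$, and hence $\Delta_\ell(n;N)=A(\mathcal P)$.

Compute this coefficient in the usual way [Iw2, Chapter 3], pairing $\gamma$ with $-\gamma$. The result is
$$\Delta_\ell(n;N)=\frac12+\pi i^{-k}\sum_{\substack{c>0\\4\mid c}}\frac{\mathrm{Kl}_+(c)+(-1)^\ell\,\mathrm{Kl}_-(c)}{c}\,J_{k-1}\Bigl(\frac{4\pi n}{Nc}\Bigr),$$
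where
$$\mathrm{Kl}_\pm(c)=\sideset{}{^*}\sum_{d\bmod c}\bar\epsilon_d\Bigl(\frac cd\Bigr)\overline{\rho(\gamma)_{1,\pm1}}\;e\Bigl(\frac{n(a+d)}{Nc}\Bigr).$$
Here $\gamma\in G$ is any matrix with bottom row $(c,d)$. By (R1), the summand depends only on $d\bmod c$.

Substitute $\gamma^*$ for $\gamma$, and use (R3) and $\bar\epsilon_{-d}=-i\epsilon_d$. This gives $\mathrm{Kl}_-(c)=-i\,\overline{\mathrm{Kl}_+(c)}$. Therefore
$$\Delta_\ell(n;N)=\frac12+2\pi\operatorname{Re}\Bigl(i^{-k}\sum_{4\mid c}\frac{\mathrm{Kl}_+(c)}c\,J_{\ell+1/2}\Bigl(\frac{4\pi n}{Nc}\Bigr)\Bigr).\tag{2.1}$$
The sum $\mathrm{Kl}_+(c)$ does not depend on $\ell$. We normalise it by
$$\mathcal K_N(c)=\sqrt{N/c}\;e\Bigl(-\frac{2n}{Nc}\Bigr)\mathrm{Kl}_+(c).$$

### 2.3. Summing over the weight

Let $P_\ell$ be the Legendre polynomials. For an integer $M\ge1$, Rodrigues' formula gives
$$\Phi_M(t):=(M+1)\Bigl(\frac{1+t}2\Bigr)^M=\sum_{\ell\ge0}(2\ell+1)b_\ell(M)P_\ell(t),\qquad b_\ell(M)=\prod_{j=0}^{\ell-1}\frac{M-j}{M+2+j}.$$
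The numbers $b_\ell(M)$ are nonnegative, nondecreasing in $M$, and zero for $\ell>M$. They satisfy
$$1-\frac{\ell(\ell+1)}M\le b_\ell(M)\le\exp\Bigl(-\frac{\ell^2}{2M+1}\Bigr).\tag{2.2}$$

**Proposition 2.2.** *For each integer $K\ge1$ there is a smooth function $W$ on $(0,\infty)$, depending only on $K$, such that*
$$x^jW^{(j)}(x)\ll\min(x,\,1,\,K^2/x)\qquad(0\le j\le3)\tag{2.3}$$
*and*
$$\frac{\mathcal M(K;n)}{36N}\le \frac52K^2+2\pi\sqrt{8n}\,\operatorname{Re}\Bigl(i^{-3/2}\sum_{4\mid c}\frac{\mathcal K_N(c)}{Nc}\,W\Bigl(\frac{4\pi n}{Nc}\Bigr)\Bigr).\tag{2.4}$$

*Proof.* Put $M=5K^2$ and $h_\ell=b_\ell(M)-b_\ell(4)$. Then $h_0=0$, every $h_\ell$ is nonnegative, and $\sum(2\ell+1)h_\ell=M-4$. For $2\le\ell\le K$ we have $h_\ell\ge\frac35-\frac27>\frac14$.

The classical identity
$$i^{-\ell}J_{\ell+1/2}(x)=\sqrt{\frac{2x}\pi}\cdot\frac12\int_{-1}^1P_\ell(t)e^{-ixt}dt$$
gives
$$\sum_\ell(2\ell+1)h_\ell\, i^{-\ell}J_{\ell+1/2}(x)=\sqrt{2x/\pi}\;e^{-ix}W(x),$$
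where
$$W=W_M-W_4,\qquad W_M(x)=(M+1)\int_0^1(1-s)^Me^{2ixs}ds.$$
Multiply (2.1) by $(2\ell+1)h_\ell$ and sum over all $\ell\ge1$. By positivity we may keep only the even $\ell\le K$ on the left. Lemma 2.1 then gives (2.4).

Let $j\le3$ and $M\ge4$. A trivial estimate gives $W_M^{(j)}(x)\ll M^{-j}$. Integrating by parts $j+1$ times gives $W_M^{(j)}(x)\ll Mx^{-j-1}$. Together with $W(0)=0$, these prove (2.3). ∎

## 3. The Kloosterman sums

From now on, $q=-4n$.

**Lemma 3.1.** *Let $4\mid c$. Write $c=c_0c_1$ with $c_0\mid(2nN)^\infty$ and $(c_1,2nN)=1$.*

*(a) We have $|\mathcal K_N(c)|\le\tau(c_1)\,c_0^{1/2}$.*

*(b) If $(c_0,N)=1$, then*
$$\mathcal K_N(c)=\sum_{\xi\bmod c_0}\lambda(\xi)\,\xi(Nc_1)\Bigl(\frac n{Nc_1}\Bigr)\sum_{\substack{uv=c_1\\(u,v)=1}}e\Bigl(\frac{q\,\overline{c_0Nu}}v\Bigr).$$
*Here $\xi$ runs over Dirichlet characters. The coefficients $\lambda(\xi)$ are independent of $N$ and $c_1$, and $\sum_\xi|\lambda(\xi)|\ll_\varepsilon c_0^{1/2+\varepsilon}$.*

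*Proof.* In $\mathrm{Kl}_+(c)$, average over the lifts of $d$ to positive integers in the reduced classes modulo $Nc$. Choose $a\equiv\bar d\pmod{Nc}$. Then $N\mid b$, so for fixed $c$ the matrix $\rho(\gamma)$ depends only on $d\bmod N$.

Let $\sigma=(\frac{-1}{c_1})$. Quadratic reciprocity gives $(\frac cd)=(\frac{\sigma c_0}d)(\frac d{c_1})$. By the Chinese remainder theorem,
$$e\Bigl(-\frac{2n}{Nc}\Bigr)\mathrm{Kl}_+(c)=\kappa\,\sideset{}{^*}\sum_{d\bmod c_1}\Bigl(\frac d{c_1}\Bigr)e\Bigl(\frac{n\overline{Nc_0}\,(d+\bar d-2)}{c_1}\Bigr),\tag{3.1}$$
where
$$\kappa=\frac{\varphi(c_0)}{\varphi(Nc_0)}\sideset{}{^*}\sum_{d\bmod Nc_0}\bar\epsilon_d\Bigl(\frac{\sigma c_0}d\Bigr)\overline{\rho(\gamma)_{1,1}}\;e\Bigl(\frac{n\bar c_1(d+\bar d-2)}{Nc_0}\Bigr).$$

Salié's formula [IK, Lemma 12.4] states that for $(2m,c_1)=1$,
$$\sideset{}{^*}\sum_{d\bmod c_1}\Bigl(\frac d{c_1}\Bigr)e\Bigl(\frac{m(d+\bar d)}{c_1}\Bigr)=\epsilon_{c_1}\Bigl(\frac m{c_1}\Bigr)\sqrt{c_1}\sum_{y^2\equiv1\,(c_1)}e\Bigl(\frac{2my}{c_1}\Bigr).$$
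The roots $y$ correspond to coprime factorisations $c_1=uv$, through $y\equiv1\pmod u$ and $y\equiv-1\pmod v$. So the sum in (3.1) equals
$$\epsilon_{c_1}\Bigl(\frac{nNc_0}{c_1}\Bigr)\sqrt{c_1}\sum_{\substack{uv=c_1\\(u,v)=1}}e\Bigl(\frac{q\,\overline{c_0Nu}}v\Bigr).$$
By (R4), $|\kappa|\le(N_0/N)^{1/2}\varphi(c_0)/\varphi(N_0)\le c_0N^{-1/2}$. This proves (a).

Now suppose $(c_0,N)=1$, and put $t=Nc_1$. By (R4), the phases modulo $N$ in $\kappa$ cancel. Thus $\kappa=(\frac{nc}N)N^{-1/2}\kappa_\sigma(t)$, where
$$\kappa_\sigma(t)=\sideset{}{^*}\sum_{d\bmod c_0}\bar\epsilon_d\Bigl(\frac{\sigma c_0}d\Bigr)e\Bigl(\frac{n\bar t(d+\bar d-2)}{c_0}\Bigr).$$
Since $N\equiv1\pmod4$, we have $(\frac{c_1}N)(\frac N{c_1})=1$ and $t\equiv c_1\pmod4$. Hence
$$\mathcal K_N(c)=c_0^{-1/2}\epsilon_t\Bigl(\frac{c_0}t\Bigr)\kappa_\sigma(t)\cdot\Bigl(\frac nt\Bigr)\sum_{\substack{uv=c_1\\(u,v)=1}}e\Bigl(\frac{q\,\overline{c_0Nu}}v\Bigr).$$
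Both $\epsilon_t$ and $\sigma$ depend only on $t\bmod4$, and $(\frac{c_0}\cdot)$ is a character modulo $c_0$. So it suffices to show that, for fixed $\sigma$, the multiplicative Fourier coefficients of $\kappa_\sigma$ have $\ell^1$-norm $O(c_0^{1+\varepsilon})$.

The function $\kappa_\sigma$ has period $c_2=c_0/(n,c_0)$. By Cauchy–Schwarz, Parseval and orthogonality, the square of that norm is at most
$$\sideset{}{^*}\sum_{t\bmod c_2}|\kappa_\sigma(t)|^2\le c_2\Bigl(\frac{c_0}{c_2}\Bigr)^2\,\#\bigl\{d,d'\in(\mathbb Z/c_2)^\times:(d-d')(dd'-1)=0\bigr\}.$$
To count these pairs, fix $r=(d-d',c_2)$ and put $s=(r,c_2/r)$. Then $d'\equiv d\pmod r$ and $dd'\equiv1\pmod{c_2/r}$. Hence $d^2\equiv1\pmod s$, and $d$ determines $d'$ modulo $c_2/s$. There are therefore $O(c_2^{1+\varepsilon})$ pairs in all, which proves (b). ∎

## 4. Trilinear forms with Kloosterman fractions

Let $n$ be large, and let
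$$\log n\le S\le n^{1/14}.\tag{4.1}$$
Let $\mathcal N$ be the set of products $p_1p_2$ of primes with $p_i\equiv1\pmod4$, $p_i\nmid n$ and $S^2<p_1\le2S^2<p_2\le4S^2$.

In this section $P,U,V\ge1$ and $X=PUV\le n^4$. We consider
$$\mathcal T=\sum_{m\asymp P}\ \sum_{u\asymp U}\sum_{\substack{v\asymp V\\(v,mu)=1}}\alpha_m\beta_u\nu_v\,e\Bigl(\frac{q\,\overline{mu}}v\Bigr).$$
We assume that $|\alpha_m|,|\nu_v|\le1$, that $\alpha$ and $\nu$ are supported on integers coprime to $q$, and that $\sum|\beta_u|^2\preccurlyeq U$.

### 4.1. A fourth moment

**Lemma 4.1.** *If $P=S^4$ and $\alpha$ is supported on $\mathcal N$, then*
$$|\mathcal T|^4\preccurlyeq X^4\Bigl(1+\frac VU\Bigr)\Bigl(\frac1{P^2}+\frac P{V^2}\Bigr).$$

*Proof.* Put
$$A(x,v)=\sum_{(m,v)=1}\alpha_me(x\bar m/v),\qquad \mathcal A=\sum_{v\asymp V}\ \sideset{}{^*}\sum_{x\bmod v}|A(x,v)|^4.$$
For each $v$ coprime to $q$, the residue $q\bar u$ takes any given value $O(1+U/V)$ times. Hölder's inequality gives $|\mathcal T|^4\preccurlyeq(UV)^3(1+U/V)\mathcal A$. So it suffices to prove
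$$\mathcal A\preccurlyeq(V^2+P^3)P^2.\tag{4.2}$$

For $m_1,m_2\in\mathcal N$ write $1/m_1+1/m_2=a/b$ in lowest terms. Then $ab\ll P^3$. Call the pair *exceptional* if some prime $p\mid m_1m_2$ does not divide $b$.

For such a pair, $p$ divides both $m_1$ and $m_2$, and $p\mid m_1/p+m_2/p$. Since $m_2/p\le 4S^2<4p$, each $m_1$ lies in $O(1)$ exceptional pairs. These pairs therefore contribute $O(P)$ to $A(x,v)^2$, and $O(V^2P^2)$ to $\mathcal A$.

For every other pair, $m_1$ and $m_2$ divide $b$, and $(m_1m_2,v)=1$ is equivalent to $(b,v)=1$. Their contribution to $A(x,v)^2$ is thus
$$\sum_{(b,v)=1}c_{a,b}\,e(xa\bar b/v),$$
where $c_{a,b}\ll1$ is independent of $x,v$ and is supported on $O(P^2)$ coprime pairs.

Split this sum according to $r=(a,v)$, and apply Cauchy–Schwarz over $r\mid v$. Cancel $r$ from $a$ and $v$. Each reduced class modulo $v/r$ has at most $r$ lifts modulo $v$. By (1.1), the contribution to $\mathcal A$ is
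$$\preccurlyeq\sum_r r\Bigl(\frac{V^2}{r^2}+\frac{P^3}r\Bigr)\sum_{r\mid a}|c_{a,b}|^2\preccurlyeq(V^2+P^3)P^2.$$
This proves (4.2). ∎

### 4.2. Differencing and divisor switching

We need a hybrid large sieve in a progression. Let $T\ge1$ and $1\le h\le P$. Let $(x_v)$ be supported on integers $v\asymp V$ in one residue class modulo $h$. Then
$$\sum_{P<p\le2P}\ \sideset{}{^*}\sum_{\psi\bmod p}\int_{-T}^T\Bigl|\sum_vx_v\psi(v)v^{it}\Bigr|^2dt\ll\Bigl(P^2T+\frac Vh\Bigr)\sum|x_v|^2.\tag{4.3}$$

To prove this, first restrict $v$ to an interval of length $Y$. Gauss sums give
$$\sideset{}{^*}\sum_{\psi\bmod p}\Bigl|\sum x_v\psi(v)\Bigr|^2\le\sideset{}{^*}\sum_{a\bmod p}\Bigl|\sum x_ve(av/p)\Bigr|^2.$$
Write $v=v_0+hj$ and note that $p\nmid h$. The additive large sieve bounds the sum of the right side over $p$ by $O\bigl((P^2+Y/h)\sum|x_v|^2\bigr)$. Inserting this into (1.3), with $Y\ll V/T$, gives (4.3).

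**Lemma 4.2.** *Suppose $\alpha$ is supported on primes in $(P,2P]$, and $PU\le V\le n^{1/2}$. Then*
$$|\mathcal T|^2\preccurlyeq X^2P^{-1}+XP^{3/2}n^{1/2}.$$

*Proof.* **Step 1: differencing.** Write $p$ for $m$. The terms with $p\mid u$ contribute $\preccurlyeq UV=X/P$ to $\mathcal T$, and we discard them. In the other terms $p,u,v$ are pairwise coprime, so
$$\frac{\overline{pu}}v\equiv-\frac{\overline{pv}}u-\frac{\overline{uv}}p+\frac1{puv}\pmod1.$$
The sum over $v$ is therefore $\sum_v\phi(v)f(v)$, where $\phi(v)=1_{(v,u)=1}e(-q\overline{pv}/u)$ has period $u$, and
$$f(v)=\nu_v1_{p\nmid v}\,e\Bigl(-\frac{q\,\overline{uv}}p+\frac q{puv}\Bigr).$$

Let $H=\lfloor P\rfloor$, so that $Hu\ll V$. Average over the shifts $v\mapsto v+ju$ with $1\le j\le H$, and apply Cauchy–Schwarz:
$$\Bigl|\sum_v\phi(v)f(v)\Bigr|^2\ll\frac V{H^2}\sum_v\Bigl|\sum_{j=1}^Hf(v+ju)\Bigr|^2.$$
For $v'=v+hu$ we have
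$$f(v)\overline{f(v')}=\nu_v\bar\nu_{v'}\,\Omega_{p,h}(vv'),\qquad \Omega_{p,h}(r):=1_{p\nmid r}\;e\Bigl(-\frac{qh\bar r}p+\frac{qh}{pr}\Bigr).$$
The function $\Omega_{p,h}$ does not involve $u$.

Apply Cauchy–Schwarz in $(p,u)$, and majorise the range of $u$ by $\omega(u/U)$ for a fixed nonnegative $\omega\in C_c^\infty(0,\infty)$. Expand the square and restore the terms with $p\mid u$, at a cost of $O(UV)$ for each $h$. Negative $h$ give the complex conjugates of positive $h$. We obtain
$$|\mathcal T|^2\preccurlyeq \frac{X^2}P+X\max_{1\le h<H}|B_h|,\tag{4.4}$$
where
$$B_h=\sum_{\substack{P<p\le2P\\p\nmid q}}\ \sum_{v\equiv v'\,(h)}\omega\Bigl(\frac{v'-v}{hU}\Bigr)\nu_v\bar\nu_{v'}\,\Omega_{p,h}(vv').$$

**Step 2: localisation.** Split the range of $v$ into intervals of length $hU$ and into classes modulo $h$. This gives $O(V/U)$ pieces. In each piece, $v$ and $v'$ lie in a set $\mathcal J$ of $O(U)$ integers of size $\asymp V$. This set is contained in one class modulo $h$ and in an interval of length $O(hU)$.

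Fourier inversion of $\omega$ separates $v$ from $v'$ at bounded cost. Hence $B_h\ll (V/U)\sup|B|$, where
$$B=\sum_p\sum_{v,v'\in\mathcal J}x_vy_{v'}\,\Omega_{p,h}(vv'),$$
and the supremum is over such sets $\mathcal J$ and coefficients $|x_v|,|y_v|\le1$.

**Step 3: the large sieve.** Since $p\nmid qh$,
$$1_{p\nmid r}\,e\Bigl(-\frac{qh\bar r}p\Bigr)=\frac1{p-1}\sum_{\psi\bmod p}\mathfrak g(\psi)\bar\psi(-qh)\psi(r),$$
where $\mathfrak g(\psi)$ is the Gauss sum. The principal characters contribute $O(U^2)$ to $B$. For the other characters, $|\mathfrak g(\psi)|=\sqrt p$.

Put
$$\delta=\frac{hU}V\le1,\qquad \Lambda=\frac{nh}{PV^2}\le \frac n{V^2}.$$
The numbers $\log(vv')$ lie in an interval of length $O(\delta)$. Let $\eta$ be a smooth cutoff at scale $\delta$ that equals $1$ on this interval, and write
$$\eta(s)\,e\bigl(qhe^{-s}/p\bigr)=\int_{\mathbb R} F_p(t)e^{its}dt.$$
The trivial bound and the second derivative test give $F_p(t)\ll\min(\delta,\Lambda^{-1/2})$. By repeated integration by parts, the range $|t|>T:=n^\varepsilon(\Lambda+\delta^{-1})$ is negligible.

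Cauchy–Schwarz and (4.3) now bound the contribution of the nonprincipal characters to $B$ by
$$\ll P^{-1/2}\min(\delta,\Lambda^{-1/2})\Bigl(P^2T+\frac Vh\Bigr)U\ll n^\varepsilon P^{3/2}(\Lambda^{1/2}+1)U+U^2.$$
Since $V\le n^{1/2}$, we conclude that $B\preccurlyeq U^2+P^{3/2}Un^{1/2}/V$. Thus $B_h\preccurlyeq UV+P^{3/2}n^{1/2}$, and (4.4) proves the lemma. ∎

### 4.3. Completion

**Lemma 4.3.** *Suppose $\alpha$ is supported on primes in $(P,2P]$, and $V\ge\max(PU,n^{1/2})$. Then*
$$|\mathcal T|^2\preccurlyeq X^2\bigl(P^{-1}+(P/V)^{1/2}\bigr).$$

*Proof.* Cauchy–Schwarz in $(u,v)$ and reciprocity give
$$|\mathcal T|^2\preccurlyeq UV\Bigl(X+\sum_{p\ne p'}\sum_{u\asymp U}\Bigl|\sum_{\substack{v\asymp V\\(v,r)=1}}e\Bigl(-\frac{D\bar v}r+\frac D{rv}\Bigr)\Bigr|\Bigr).$$
Here $r=pp'u$, $D=q(p'-p)$, and $v$ runs over an interval. Since $p,p'\nmid q$, we have $(D,r)=(D,u)$.

We have $|D|/(rV)\ll n/X$. Split the range of $v$ into $O(1+\sqrt{n/X})$ intervals $J$, on each of which $D/(rv)$ is a linear function plus a function of total variation $O(1)$. Partial summation, completion and Weil's bound estimate the sum over $J$ by
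$$\preccurlyeq(D,u)^{1/2}\bigl(r^{1/2}+|J|r^{-1/2}\bigr).$$

The hypotheses give $r^{1/2}\ll(PV)^{1/2}$ and $r^{1/2}\sqrt{n/X}\ll(Pn/V)^{1/2}\le(PV)^{1/2}$. So the full sum over $v$ is $\preccurlyeq(D,u)^{1/2}\bigl((PV)^{1/2}+V/P\bigr)$. Finally $\sum_{u\asymp U}(D,u)^{1/2}\preccurlyeq U$, and the lemma follows. ∎

## 5. Proof of Theorem 2

We first combine the three lemmas. Keep the assumption (4.1).

**Proposition 5.1.** *Let $c_0\le S^2$ with $c_0\mid(2n)^\infty$. Let $\chi$ be a nonprincipal character modulo $4nc_0$, and let $t\in\mathbb R$. Suppose $U_0,V\ge1$ and $X=c_0S^4U_0V\le n^4$. Then*
$$\mathcal T_0:=c_0^{1/2}\sum_{N\in\mathcal N}\ \sum_{U_0\le u<2U_0}\sum_{\substack{V\le v<2V\\(v,Nu)=1}}\chi(Nuv)(Nuv)^{it}e\Bigl(\frac{q\,\overline{c_0Nu}}v\Bigr)$$
*satisfies*
$$\mathcal T_0\preccurlyeq(1+|t|)\Bigl(\frac XS+X^{1/2}S^{3/2}n^{1/4}\Bigr).$$

*Proof.* The factor $\chi(v)$ restricts $v$ to be coprime to $qc_0$. Note also that $S^5\le S^{3/2}n^{1/4}$.

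**Case 1: $V>X^{1/2}$.** Write $N=p_1p_2$. Take $m=p_1$, and regard $c_0p_2u$ as the second variable. Then $P=S^2$ and $U=c_0S^2U_0$, so $PU<V$.

The coefficients $\beta$ are $\preccurlyeq c_0^{1/2}$ and are supported on multiples of $c_0$. Hence $\sum|\beta|^2\preccurlyeq U$. If $V\le n^{1/2}$, Lemma 4.2 gives the claim. Otherwise $V\ge S^7$, and Lemma 4.3 gives $\mathcal T_0\preccurlyeq X/S$.

**Case 2: $S^4<V\le X^{1/2}$.** Apply Lemma 4.1 with $m=N$ and second variable $c_0u$. Now $P=S^4$ and $P<V\le PU$, so $|\mathcal T_0|^4\preccurlyeq X^4(P^{-1}+P^2/X)$. Thus
$$\mathcal T_0\preccurlyeq X/S+X^{3/4}S^2\ll X/S+X^{1/2}S^5.$$

**Case 3: $V\le S^4$.** Expand the exponential in characters modulo $v$. A character of conductor $f$, with $v=rf$, has coefficient at most $f^{1/2}/\varphi(v)\preccurlyeq r^{-1}f^{-1/2}$. Hence for some $r,R\le2V$,
$$\mathcal T_0\preccurlyeq c_0^{1/2}R^{-1/2}\sum_{\substack{R\le f<2R\\(f,2n)=1}}\ \sideset{}{^*}\sum_{\psi\bmod f}|A(\psi)B(\psi)|,$$
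where
$$A(\psi)=\sum_{\substack{N\in\mathcal N\\(N,r)=1}}\chi\psi(N)N^{it},\qquad B(\psi)=\sum_{\substack{U_0\le u<2U_0\\(u,r)=1}}\chi\psi(u)u^{it}.$$
We have $c_0S^4U_0=X/V\ll X/R$. The classical large sieve therefore gives
$$\mathcal T_0\preccurlyeq\frac{X^{1/2}}R(R+S^2)(R+U_0^{1/2})\ll X^{1/2}S^4+\frac X{S^2}+\frac X{(c_0R^3)^{1/2}}.$$
This suffices if $c_0R^3\ge S^2$.

Suppose instead that $c_0R^3<S^2$. Each $\chi\psi$ is nonprincipal, because $\chi$ and $\psi$ have coprime moduli. Its modulus is $O(nS^2)$. By (1.2), Möbius inversion and partial summation,
$$B(\psi)\preccurlyeq(1+|t|)\,U_0^{1/2}(nS^2)^{3/16}.$$
The large sieve gives $\sum_f\sum^*_\psi|A(\psi)|\ll RS^4$. Hence
$$\mathcal T_0\preccurlyeq(1+|t|)\,X^{1/2}S^{19/8}n^{3/16}\le(1+|t|)\,X^{1/2}S^{3/2}n^{1/4},$$
where the last step uses $S\le n^{1/14}$. ∎

### Squarefree $n$

We may assume that $K$ is an integer. If $n$ is bounded, then (2.4) with one fixed $N$, together with Lemma 3.1(a), gives $\mathcal M(K;n)\ll K^2$.

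Now let $n$ be large and squarefree, and let $S$ satisfy (4.1). We claim that
$$\mathcal M(K;n)\preccurlyeq K^2S^4+n^{1/2}/S.\tag{5.1}$$

Since $S\ge\log n$, the prime number theorem in progressions gives $\sum_{N\in\mathcal N}1/N\gg(\log n)^{-2}$. Summing (2.4) over $\mathcal N$, we get
$$\mathcal M(K;n)\preccurlyeq K^2S^4+n^{1/2}|\Sigma|,\qquad \Sigma=\sum_{N\in\mathcal N}\sum_{4\mid c}\frac{\mathcal K_N(c)}{Nc}\,W\Bigl(\frac{4\pi n}{Nc}\Bigr).$$

Write $c=c_0c_1$ as in Lemma 3.1. By (2.3), $W(x)\ll x^\varepsilon$. Also $\sum_{c_0\mid(2nN)^\infty}c_0^{-\varepsilon}\preccurlyeq1$. So by Lemma 3.1(a), the terms with $c_0>S^2$ contribute $\preccurlyeq1/S$ to $\Sigma$.

If $c_0\le S^2$, then $c_0$ is coprime to every $N\in\mathcal N$. Thus $c_0\mid(2n)^\infty$, and there are $\preccurlyeq1$ such $c_0$. For each of them apply Lemma 3.1(b), and put $\chi=\xi\cdot(\frac{4n}\cdot)$. This character modulo $4nc_0$ is nonprincipal, because $(\frac{4n}\cdot)$ has conductor at least $n>c_0$.

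The character $\chi$ enforces $(uv,2n)=1$. The remaining conditions are $(v,Nu)=1$ and $(u,N)=1$. We drop the second at a cost $\preccurlyeq S^{-2}$, by a trivial estimate.

Split $u$ and $v$ into dyadic ranges, and put $X=c_0S^4U_0V$. Since $W(x)\ll x$, the ranges with $X>n^4$ contribute $O(n^{-2})$. In every other range, (2.3) and Mellin inversion give
$$\frac1yW\Bigl(\frac{4\pi n}y\Bigr)=\frac1X\int_{\mathbb R}\widetilde W(t)y^{it}dt\quad(y\asymp X),\qquad\widetilde W(t)\ll\frac{\min(1,K^2X/n)}{(1+|t|)^3}.$$
Now use Proposition 5.1 and the inequality $\min(1,K^2X/n)\le K\sqrt{X/n}$. This gives
$$n^{1/2}\,\Sigma\preccurlyeq n^{1/2}/S+KS^{3/2}n^{1/4}.$$
The last term is the geometric mean of $K^2S^4$ and $n^{1/2}/S$. This proves (5.1).

Theorem 2 for squarefree $n$ follows on choosing
$$S=\min\Bigl(n^{1/14},\ \max\bigl(\log n,\ (n^{1/2}/K^2)^{1/5}\bigr)\Bigr).$$

### General $n$

Write $n=n_0m^2$ with $n_0$ squarefree. Then $m$ is odd, since $4\nmid n$. Choose an orthonormal basis of $\mathcal S_\ell$ consisting of eigenforms of the Hecke operators $T(p^2)$ for odd $p$.

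As $k\geq 5/2$, their Shimura lifts are cuspidal. Shimura's Euler product [Sh, Theorem 1.9] and Deligne's bound [De] give
$$|a_g(n_0m^2)|\le\tau(m)^2m^{k-1}|a_g(n_0)|.$$
Hence $\mathcal M(K;n)\le\tau(m)^4\mathcal M(K;n_0)$. The bound in Theorem 2 increases with $n$, so the proof is complete. ∎

## 6. The norms of the theta series

Fix a unit vector $\mathbf w$, and put
$$Y_\ell(m)=\sum_{\mathbf x\in E(m)}P_\ell\Bigl(\frac{\mathbf x\cdot\mathbf w}{|\mathbf x|}\Bigr).$$
This vanishes for odd $\ell$. For even $\ell\ge2$, the function $Q(\mathbf x)=|\mathbf x|^\ell P_\ell(\mathbf x\cdot\mathbf w/|\mathbf x|)$ is a homogeneous harmonic polynomial. So by [Sh, §2],
$$\theta_\ell(z)=\sum_{\mathbf x\in\mathbb Z^3}Q(\mathbf x)e(|\mathbf x|^2z)=\sum_{m\ge1}m^{\ell/2}Y_\ell(m)e(mz)$$
lies in $\mathcal S_\ell$. The definition of $\Delta_\ell$ gives
$$|Y_\ell(n)|^2\le n^{1/2}\Delta_\ell(n)\,\Theta_\ell,\qquad\Theta_\ell:=\frac{(4\pi)^{k-1}}{\Gamma(k-1)}\|\theta_\ell\|^2.\tag{6.1}$$

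**Lemma 6.1.** *Uniformly in $\mathbf w$, we have $\sum_{2\le\ell\le K,\ \ell\text{ even}}\Theta_\ell\ll_\varepsilon K^{1+\varepsilon}$.*

*Proof.* It suffices to treat $K/2<\ell\le K$, with $K\geq 2$ an integer and $\varepsilon\le1/4$.

**Step 1: reduction to short vectors.** Put
$$\vartheta_1(z)=\theta_\ell(z/2),\qquad \vartheta_2(z)=\sum_{\mathbf x\in(\mathbb Z+1/2)^3}Q(\mathbf x)e(|\mathbf x|^2z/2).$$
By Poisson summation, the function
$$y^k\bigl(|\vartheta_1(z)|^2+|\vartheta_1(z+1)|^2+|\vartheta_2(z)|^2\bigr)$$
is invariant under $SL_2(\mathbb Z)$. The map $z\mapsto2z$ conjugates $G$ to $\Gamma(2)$. Hence $\|\theta_\ell\|^2$ is at most $6\cdot2^{-k}$ times the integral of this function over $|x|\le1$, $y\ge\frac12$, against $y^{-2}dx\,dy$.

The coefficients of $\vartheta_2$ are $(m/4)^{\ell/2}Y_\ell(m)$ with $m\equiv3\pmod8$. Parseval therefore gives
$$\Theta_\ell\ll\sum_{m\ge1}\frac{|Y_\ell(m)|^2}{\sqrt m}\,\frac{\Gamma(k-1,\pi m/4)}{\Gamma(k-1)}.$$
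The incomplete gamma function satisfies $\Gamma(s,y)\le2\Gamma(s)e^{-y/(2s)}$ for $s\ge1$. So we may restrict to $m\le R^2$, where $R=K^{1/2+\varepsilon}$, with negligible error.

**Step 2: the sum over $\ell$.** Let $M=5K^2$. The product formula for Legendre polynomials gives, for $\alpha,\beta\in[0,\pi]$,
$$\sum_\ell(2\ell+1)b_\ell(M)P_\ell(\cos\alpha)P_\ell(\cos\beta)=\frac{M+1}\pi\int_0^\pi\Bigl(1-\sin^2\tfrac{\alpha-\beta}2-\sin\alpha\sin\beta\,\sin^2\tfrac\phi2\Bigr)^Md\phi .$$
This is negligible if $|\alpha-\beta|>K^{\varepsilon-1}$. Otherwise it is
$$\ll M(1+M\sin\alpha\sin\beta)^{-1/2}\ll \frac{K^{2+\varepsilon}}{1+K\sin\alpha}.$$

Call $(\mathbf x,\mathbf x')$ a *close pair* if $0<|\mathbf x|=|\mathbf x'|\le R$ and their angles with $\mathbf w$ differ by at most $K^{\varepsilon-1}$. Let $d(\mathbf x)$ be the distance from $\mathbf x$ to the line $\mathbb R\mathbf w$. By (2.2) and positivity,
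$$\sum_{K/2<\ell\le K}\Theta_\ell\ll1+K^\varepsilon\sum_{\text{close pairs}}\frac1{d(\mathbf x)+|\mathbf x|/K}.\tag{6.2}$$

**Step 3: counting close pairs.** Since $RK^{\varepsilon-1}\le1$, the difference $\mathbf y=\mathbf x'-\mathbf x$ of a close pair satisfies
$$|\mathbf y\cdot\mathbf w|\le1,\qquad|\mathbf y|\ll1+d(\mathbf x),\qquad2\,\mathbf x\cdot\mathbf y=-|\mathbf y|^2.$$

For each $j\geq 1$ there are $O(1)$ close pairs with $d(\mathbf x)<1$ and $j\le|\mathbf x|<j+1$. These pairs contribute $O(K\log K)$ to the sum in (6.2).

Now let $D\le d(\mathbf x)<2D$ with $1\le D\le R$. There are $O(RD^2)$ pairs with $\mathbf y=0$. If $\mathbf y\neq0$, write $\mathbf y=r\mathbf y_0$ with $\mathbf y_0$ primitive and $1\le r\ll D/|\mathbf y_0|$. Given $\mathbf y$, the vector $\mathbf x$ lies in a coset of the plane lattice $\mathbb Z^3\cap\mathbf y_0^\perp$, which has covolume $|\mathbf y_0|$. So there are $O(R^2/|\mathbf y_0|+R)=O(R^2/|\mathbf y_0|)$ choices of $\mathbf x$.

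The slab $|\mathbf y_0\cdot\mathbf w|\le1$ contains $O(Z^2)$ lattice points of length at most $Z$, for $Z\geq 1$. The number of close pairs with $D\le d(\mathbf x)<2D$ is therefore
$$\ll RD^2+R^2D\sum_{\mathbf y_0}|\mathbf y_0|^{-2}\ll R^2D\log K.$$
Each has weight at most $1/D$. Summing over dyadic $D$, the right side of (6.2) is $O(K^{1+4\varepsilon})$. ∎

## 7. Proof of Theorem 1

Combine (6.1), Lemma 6.1 and Theorem 2 by Cauchy–Schwarz. For $1\le L\le n^{1/14}$ this gives
$$\sum_{1\le\ell\le L}\ell^{1/2}|Y_\ell(n)|\preccurlyeq n^{1/4}L^{1/2}\mathcal M(L;n)^{1/2}\preccurlyeq L^{1/2}n^{13/28}.\tag{7.1}$$
For primitive vectors, $Y_\ell(n)$ is replaced by $\sum_{d^2\mid n}\mu(d)Y_\ell(n/d^2)$. This obeys the same final bound, since the bound in Theorem 2 increases with $n$.

By the theorems of Gauss and Siegel, an admissible $n$ has $\gg_\delta n^{1/2-\delta}$ primitive representations for every $\delta>0$. The rest of the proof is the same for all vectors and for primitive vectors. We may assume that $n$ is large.

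Let the endpoints of $I/\sqrt n$ be $\cos\beta$ and $\cos\alpha$, with $0\le\alpha<\beta\le\pi$. Put
$$\eta=\frac{|I|}{\sqrt n},\qquad\omega=\beta-\alpha,\qquad s=\max_{\alpha\le\phi\le\beta}\sin\phi .$$
Then $\eta\asymp\omega s$, $s\gg\omega$, and $\omega\ge\eta\ge n^{-1/14+\varepsilon}$.

Let $\sigma=\omega n^{-\varepsilon/4}$, and let $I^\pm$ be the image under cosine of $[\alpha\mp\sigma,\beta\pm\sigma]\cap[0,\pi]$. Then $|I^\pm|=\eta\,(1+O(n^{-\varepsilon/4}))$. Put $M=\lceil n^\varepsilon/\omega^2\rceil$. On the unit sphere, with its uniform probability measure, define
$$f^\pm(\mathbf x)=\int_{S^2}1_{I^\pm}(\mathbf y\cdot\mathbf w)\,\Phi_M(\mathbf x\cdot\mathbf y)\,d\mathbf y .$$
The kernel $\Phi_M$ is nonnegative and has mass $1$. As $M\sigma^2\ge n^{\varepsilon/2}$, its mass at angular distance at least $\sigma$ is $O(n^{-10})$. Hence
$$f^-(\mathbf x)-O(n^{-10})\le1_{I}(\sqrt n\,\mathbf x\cdot\mathbf w)\le f^+(\mathbf x)+O(n^{-10}).\tag{7.2}$$

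By the Funk–Hecke formula,
$$f^\pm(\mathbf x)=\sum_\ell b_\ell(M)\,a_\ell^\pm\, P_\ell(\mathbf x\cdot\mathbf w),\qquad a^\pm_\ell=\frac{2\ell+1}2\int_{I^\pm}P_\ell(t)\,dt.$$
We have $a_0^\pm=|I^\pm|/2$. For $\ell\ge1$, Bernstein's inequality $|P_\ell(\cos\phi)|\le(\ell\sin\phi)^{-1/2}$ gives $a^\pm_\ell\ll\ell^{1/2}\omega s^{1/2}$.

Put $L=n^{3\varepsilon/4}/\omega$, so that $L\le n^{1/14}$. By (2.2), the terms with $\ell>L$ are negligible. Then (7.1) gives
$$\sum_{\mathbf x\in E(n)}f^\pm\Bigl(\frac{\mathbf x}{\sqrt n}\Bigr)-\frac{|I^\pm|}2|E(n)|\preccurlyeq\omega s^{1/2}L^{1/2}n^{13/28}\ll\eta^{1/2}n^{13/28+3\varepsilon/8}\le\eta\,n^{1/2-\varepsilon/8}.$$
By Siegel's bound, this error is $O_\varepsilon(\eta\,|E(n)|\,n^{-\varepsilon/9})$. Together with (7.2), this proves the asymptotic formula.

For the last assertion, we may assume $\varepsilon<1/14$. Take $\mathbf w=(0,0,1)$ and $I=(0,n^{3/7+\varepsilon}]$. ∎
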